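# The mirror theorem for intrinsic mirrors of compact Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Siebert attach an *intrinsic mirror* family to a maximal degeneration of Calabi–Yau manifolds. We relate its periods to the genus zero Gromov–Witten invariants of the smooth fibre, for semistable degenerations with trivial canonical class. In every dimension, the generic fibre of the mirror has canonical singularities, and its volume form satisfies all the quantum differential equations. For threefolds, the Picard–Fuchs and quantum differential equations coincide, and the Yukawa couplings agree up to a nonzero constant. No toric or GIT presentation is assumed.

## 1. Introduction

### Setting

We work over $\mathbb C$. Let $g:\mathcal X\to C$ be a projective morphism from a smooth variety with $K_{\mathcal X}\sim0$ to a smooth affine curve. We assume:

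- $g$ is smooth away from $0\in C$. Its smooth fibres $X$ are connected of dimension $n\ge1$, with $H^i(X,\mathcal O_X)=0$ for $0<i<n$.
- $D=g^{-1}(0)=\sum_{i\in I}D_i$ is reduced with simple normal crossings. Every $D_\tau=\bigcap_{i\in\tau}D_i$ is connected, and some $D_\tau$ is a point.

For example, let $F$ be a Fano manifold with $|-K_F|$ base point free, and let $D\in|-K_F|$ have the properties in the second item. Successively blowing up the intersections of the $D_i$ with a general $X\in|-K_F|$ gives such a degeneration of $X$.

Choose ample line bundles $\alpha_1,\dots,\alpha_h$ forming a basis of $N^1(\mathcal X/C)_{\mathbb Q}$. Put
$$S=\mathbb C[[t_1,\dots,t_h]],\quad K=\operatorname{Frac}S,\quad t^\beta=\prod_a t_a^{\alpha_a\cdot\beta},\quad \deg\beta=\sum_a\alpha_a\cdot\beta,\quad \theta_a=t_a\partial_{t_a}.$$

**The A-side.** Let $V=\bigoplus V^k$, with $V^k\subset H^{2k}(X,\mathbb C)$, be the monodromy invariant even cohomology. It is the image of the even cohomology of a smooth compactification of $\mathcal X$. The small quantum product $\star$ of $X$ preserves $V\otimes S$. The quantum connection $\nabla_a=\theta_a+\alpha_a\star$ preserves the pairing $(x,y)=(-1)^k\int_X x\cup y$, where $x\in V^k$.

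**The B-side.** Let $R$ be the Gross–Siebert algebra of $(\mathcal X,D)$ over $S$ [GS1]. Let $\check X=\operatorname{Proj}R$, and let $\Omega$ be its canonical volume form (§2.2). For a projective resolution $Y\to\check X_K$, the space $H^n_{\rm dR}(Y/K)$ carries the Gauss–Manin action of the $\theta_a$, the Hodge filtration $F^\bullet$, and the cup pairing $Q$.

### Results

**Theorem A.**

1. *$\check X_K$ is geometrically integral, with canonical Gorenstein singularities and trivial canonical class. In particular $\Omega$ spans $F^nH^n_{\rm dR}(Y/K)$.*
2. *If $\mathcal P\in K\langle\theta_1,\dots,\theta_h\rangle$ and $\mathcal P(\nabla)1=0$, then $\mathcal P\Omega=0$ in $H^n_{\rm dR}(Y/K)$.*
3. *Let $W\subset V$ be the subring generated by the $\alpha_a$. Suppose $W\otimes S$ is preserved by each $\alpha_a\star$, and the pairing is nondegenerate on $W$. (This always holds if $n\le3$.) Then $1\mapsto\Omega$ extends to a flat injection*
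$$\Phi:W\otimes K\hookrightarrow H^n_{\rm dR}(Y/K).$$
*It satisfies $\Phi^{-1}(F^{n-k})=W^{\le k}\otimes K$ and $Q(\Phi x,\Phi y)=c\,(x,y)$, for a constant $c\in\mathbb C^*$.*

There is no mirror map, and $\Omega$ is not rescaled.

The hypothesis of (3) holds for $n\le2$ because there are no quantum corrections. For $n=3$ we have $H^2(X)=H^{1,1}(X)$, so the $\alpha_a$ span $V^1$, and hard Lefschetz gives $W=V$. In these cases nondegeneracy follows from the Hodge index theorem. For $n=3$, a base change unramified at $0$ makes $V$ the whole even cohomology.

**Corollary B.** *Let $n=3$, and let $\mathrm{GW}_\beta$ be the genus zero invariants of $X$. Then*
$$Q(\Omega,\theta_{a}\theta_{b}\theta_{e}\Omega)=c\Big(\int_X\alpha_a\alpha_b\alpha_e+\sum_{\beta\ne0}\mathrm{GW}_\beta\,(\alpha_a\!\cdot\!\beta)(\alpha_b\!\cdot\!\beta)(\alpha_e\!\cdot\!\beta)\,t^\beta\Big),$$
*and this series converges near $t=0$.*

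This is the classical mirror conjecture [CdGP] for these threefolds. I do not compute $c$, compare integral structures, or treat minimal models with singular total space.

### Previous work

Givental [Gi] and Lian–Liu–Yau [LLY] proved the classical conjecture for toric complete intersections. Their methods and later extensions need an ambient space with a group action. Ganatra–Perutz–Sheridan [GPS] deduce it from homological mirror symmetry. That conjecture is open for intrinsic mirrors; see Bai–Haney [BH] for recent progress.

Within the Gross–Siebert programme, the best results I know are these:

- Ruddat–Siebert [RS] computed the periods with one logarithm for toric degenerations, proving that the coordinates are canonical.
- Johnston [J2] recovered quantum periods of Fano varieties from mirror algebras.
- Van Garrel–Ruddat–Siebert [vGRS] treated the pair $(\mathbb P^2,E)$.
- Van Garrel–Siebert [vGS] treated local $\mathbb P^2$ in October 2026. They call the general problem "a challenge for almost two decades", and name intrinsic mirror pairs as a possible future extension.
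- Keel–White [KW] proved that the generic fibre of their non-archimedean mirror is log canonical, under a minimality hypothesis.

To my knowledge, Theorem A is the first general mirror theorem for intrinsic mirrors of compact Calabi–Yau manifolds.

### Method

Johnston [J1] showed that finitely many structure constants of $R$ at a time are orbifold invariants of a blow-up. He used this to transfer identities in the degree zero part of Tseng–You's relative quantum cohomology. We use the whole quantum connection of that theory.

Its Fourier transform maps to the local cohomology of the mirror, with pole order bounded independently of the curve degree (§4). This bound lets us sum over all degrees and pass to the logarithmic theory (§5). The reverse inclusion of differential equations needs the mirror to have canonical singularities. We prove this using minimal rational curves and the Cartier operator (§6).

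Fourier transforms of relative quantum connections also appear in Pomerleano–Seidel [PS]. The use of pole order goes back to Griffiths and Dwork.

## 2. Results used

Write $\mathfrak m$ for the maximal ideal of the base ring. A subscript $m$ denotes an object over the base modulo $\mathfrak m^m$. Put $D\cdot\beta=(D_i\cdot\beta)_{i\in I}$, and let $e_i$ be the standard basis of $\mathbb Z^I$.

### 2.1. The dual complex

Let $\Delta=\{\tau:D_\tau\ne\emptyset\}$, and let $B$ be the set of $p\in\mathbb N^I$ with support in $\Delta$. The link of each face $\tau$, including $\emptyset$, is a rational homology sphere of dimension $n-|\tau|$ [KX, NX].

Hence the Stanley–Reisner ring $\mathbb C[\Delta]=\bigoplus_{p\in B}\mathbb Cu^p$ is Gorenstein. Its canonical module has a generator $\delta$ of multidegree $0$ [St, Ch. II]. The same holds for subdivisions of $\Delta$. We write $u_\tau=\prod_{i\in\tau}u_i$.

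### 2.2. The Gross–Siebert algebra

By [GS1], $R=\bigoplus_{p\in B}S\vartheta_p$ is a commutative algebra with
$$\vartheta_p\vartheta_q=\sum_{r,\beta}N^\beta_{pqr}\,t^\beta\vartheta_r .$$
Here $N^\beta_{pqr}$ counts genus zero punctured maps with markings $x_1,x_2,x_{\rm out}$ of contact orders $p,q,-r$. The last marking is constrained to any chosen point of the open stratum given by $\operatorname{supp}r$.

The number $N^\beta_{pqr}$ vanishes unless $p+q-r=D\cdot\beta$. So $R$ is graded by the *level* $\sum p_i$. We have $R_1=\mathbb C[\Delta]$, so the elements $u_i=\vartheta_{e_i}$ generate $R$.

By [GS2, Theorems B and C], $R_m$ is the ring of theta functions of a finite consistent wall structure with rational coefficients. The construction of [GHS] then gives the following.

- Each chamber $x$ in the cone over a maximal face $\sigma$ gives an isomorphism
$$\varepsilon_x:R_m[u_\sigma^{-1}]\to S_m[z_i^{\pm1}:i\in\sigma],\qquad \varepsilon_x(u_i)\equiv z_i \pmod{\mathfrak m}\quad(i\in\sigma).$$
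- If $r$ lies in the closure of $x$, the coefficient of $z^r$ in $\varepsilon_x(f)$ equals the coefficient $[\vartheta_r]f$ of $\vartheta_r$ in $f$. This is [GHS, Theorem 3.24] with one factor $\vartheta_0$.
- For fixed $m$, these data and all structure constants are defined over $\mathbb Z$ with finitely many primes inverted.

Wall crossing preserves $\bigwedge dz_i/z_i$, and this form generates the dualizing sheaf on the codimension one charts. After orienting $\Delta$, these forms glue outside codimension two. So they define a generator $\Omega$ of $\omega_{R/S}$, of level $0$. We also write $\Omega$ for the form on $\check X$ obtained by contracting with the Euler field.

### 2.3. Orbifold invariants

A *modification* $\pi:\mathcal X'\to\mathcal X$ is a projective morphism given by a unimodular subdivision of the cone over $\Delta$. The following applies to $\mathcal X$ and to its modifications, with $D$ the reduced central fibre. In each case $K+D\sim0$.

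The state space of Tseng–You [TY] is
$$H=\bigoplus_{s\in\mathbb Z^I}H_s,\qquad H_s=H^{\rm even}(D_{\operatorname{supp}s}).$$
Poincaré duality pairs $H_s$ with $H_{-s}$. A class $\gamma\in H^{2k}$ in sector $s$ is written $[\gamma]_s$, and has *degree* $k+\#\{i:s_i<0\}$.

The invariant $\langle x_1,\dots,x_k\rangle_\beta$ is defined using the root stack of large coprime orders $r_i$ along the $D_i$. The sector $s$ has ages $s_i/r_i$ modulo $1$. One multiplies the genus zero invariant of this stack by $\prod r_i^{\nu_i}$, where $\nu_i$ counts markings with $s_i<0$.

Tseng and You prove that the result is independent of the $r_i$, and satisfies the WDVV, unit and divisor equations. It vanishes unless the sectors sum to $D\cdot\beta$ and the degrees sum to $n+k-2$.

We apply this to a projective compactification and to curves contracted by $g$. Each such curve lies in one fibre. So the quantum product is compatible with restriction to the preimage of a small disc about $0$, which retracts to $D$. We therefore replace $H_0$ by its image in $H^{\rm even}(D)$. Only curves in $\mathcal X$ then contribute.

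### 2.4. Johnston's theorem

*For any finite set of data $(p,q,r,\beta)$, there is a modification $\pi$ such that*
$$N^\beta_{pqr}=\sum_{\pi_*\beta'=\beta}\big\langle[1]_p,[1]_q,[\mathrm{pt}]_{-r}\big\rangle_{\beta'}.\tag{2.1}$$

Here $B$ is identified with the set of integral points of the subdivision. This is [J1, Theorem 1.1], in the simultaneous form used in the proof of Corollary 1.2 there. It builds on [BNR].

Johnston's targets are projective. To apply his theorem, compactify $\mathcal X$ and add enough other fibres to the boundary, with positive coefficients in the expression for the log canonical class. This changes neither $B$ nor the counts, because for $r\neq0$ all curves counted lie in $D$.

## 3. Local cohomology

Let $T$ be a power series ring in variables $t_a$ over a field containing $\mathbb C$, or one of its truncations. Let $A=T[u_i]$, where $u_i$ has level $b_i>0$. Let $R=A/\mathfrak a$ be a flat graded quotient of codimension $\kappa$. Assume that its special fibre is Gorenstein, with canonical module generated in level $0$. Set
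$$\mathcal E=H^\kappa_{\mathfrak a}(A)\,du,\qquad du=\textstyle\bigwedge_i du_i .$$
The operators $u_i$, $\partial_i=\partial/\partial u_i$ and $\theta_a$ act on $\mathcal E$.

Let $\mathcal E^{(k)}$ be the submodule killed by $\mathfrak a^k$. Local cohomology vanishes below degree $\kappa$, so
$$\mathcal E^{(k)}=\operatorname{Ext}^\kappa_A(A/\mathfrak a^k,A\,du).$$
In particular $\mathcal E^{(1)}=\omega_{R/T}$. This module is free of rank one over $R$ and commutes with base change. Write $\mathcal E_m$ and $\mathcal E_m^{(k)}$ for the modules attached to $R_m$.

**Lemma 1.** (a) *$\mathcal E_m=\mathcal E_1\otimes T_m$, with $u_i,\partial_i$ acting on the first factor and $\theta_a$ on the second.*

(b) *In each level, $\mathcal E^{(k)}_m$ is finite dimensional and $\mathcal E^{(k)}=\varprojlim_m\mathcal E^{(k)}_m$.*

*Proof.* Part (a) holds because local cohomology depends only on the radical of the ideal.

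For (b), the vanishing below degree $\kappa$ gives $\mathcal E_m^{(k)}=\operatorname{Ext}^\kappa_A(A/\mathfrak a^k,A_m\,du)$. Compute this with a graded free resolution of $A/\mathfrak a^k$. In each level we obtain the truncations of one complex of finite free $T$-modules. The Mittag-Leffler condition holds, so cohomology commutes with the limit. ∎

**Residues.** Suppose $\mathfrak a$ contains $v=u_j-f$, where $f$ is a polynomial in the other variables. Then $\mathcal E=\mathcal E^-\otimes_T v^{-1}T[v^{-1}]\,dv$, where $\mathcal E^-$ belongs to the presentation of $R$ without $u_j$.

The coefficient of $dv/v$ defines a map $\mathcal E\to\mathcal E^-$. It kills $\partial_j\mathcal E$ and identifies the two copies of $\omega_{R/T}$. By the chain rule, it commutes with the $\theta_a$ and with the remaining $u_i,\partial_i$.

**Definition.** A *realization* of $V$ in $R$ consists of $T$-linear maps $\phi,\eta_{ai}:V\otimes T\to\mathcal E^{(n+1)}$, with values in levels $0$ and $b_i$ respectively, such that:

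- **(R1)** $\theta_a\phi(\gamma)-\phi(\alpha_a\star\gamma)=\sum_i\partial_i\eta_{ai}(\gamma)$ for $\gamma\in V$ and $1\le a\le h$;
- **(R2)** $\phi(1)$ is a generator of $\omega_{R/T}$;
- **(R3)** $\phi(V^{>0})$ maps to zero under the base change $T\to T/(t_1,\dots,t_h)$.

The ring $T$ may have more than $h$ variables. The Novikov variables in $\star$ will be clear in each application.

**Lemma 2.** *If each $R_m$ has a realization after some extension of the ground field, then $R$ has a realization.*

*Proof.* By scaling, we may replace (R2) by the condition that $\phi(1)$ lies in $\mathcal E^{(1)}$ and lifts a fixed generator of $\mathcal E_1^{(1)}$. Over $T_m$, the conditions then form a finite system of inhomogeneous linear equations. So they are solvable over the ground field.

The solution sets form an inverse system of nonempty finite dimensional affine spaces. Its limit is nonempty. Now apply Lemma 1(b) over $T$ and over $T/(t_1,\dots,t_h)$. ∎

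## 4. The orbifold mirror

Let $\pi:\mathcal X'\to\mathcal X$ be a modification. Extend $\pi^*\alpha_1,\dots,\pi^*\alpha_h$ by ample line bundles to a basis of $N^1(\mathcal X'/C)_{\mathbb Q}$. Let $S'=\mathbb C[[t'_1,\dots,t'_{h'}]]$ be the corresponding Novikov ring.

Let $R'$ be the degree zero part of the Tseng–You ring of $\mathcal X'$. It has basis $[1]_p$, $p\in B$. Formula (4.2) below shows that its special fibre is the Stanley–Reisner ring of the subdivision.

**Proposition 3.** *$R'$ has a realization of $V$.*

*Proof.* We drop the primes and work modulo $\mathfrak m^m$, as Lemma 2 allows. Write $g^*(0)=\sum b_iD_i$ and $R=A/\mathfrak a$, with $u_i\mapsto[1]_{e_i}$.

**Step 1: a module over the Weyl algebra.** Let $*$ be the big quantum product at $\sum_i y_i[1]_{e_i}$. It is homogeneous if $\deg y_i=1$ and $\deg t_a=0$. Since $H$ has no negative degrees, $*$ is polynomial in $y$.

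On $M=H\otimes S_m[y]$ define
$$u_i=\partial/\partial y_i+[1]_{e_i}*{},\qquad \nabla_a=\theta_a+\alpha_a*{}\quad(1\le a\le h').$$
By the WDVV and divisor equations, the operators $u_i,y_i,\nabla_a$ commute, except that $[u_i,y_i]=1$. Thus $M$ is an $A_m$-module, and $y_i$ plays the role of $-\partial_i$.

Give $[\gamma]_s$, $t^\beta$, $u_i$, $y_i$ the *weights* $s$, $D\cdot\beta$, $e_i$, $-e_i$. This defines a $\mathbb Q^I$-grading on $M$, preserved by the $\nabla_a$. A weight $s$ has level $\sum b_is_i$, and $S_m$ has level $0$.

Let $F_k\subset M$ be the part of degree at most $k$. The operator $u_i$ preserves $F_k$, and acts on $F_k/F_{k-1}$ as $[1]_{e_i}*$. By associativity, $\mathfrak aF_k\subset F_{k-1}$. Therefore
$$\mathfrak a^{k+1}F_k=0.\tag{4.1}$$

**Step 2: the classical limit.** On $M_1=H[y]$, the divisor equation gives $\nabla_a=\alpha_a\cup$. We claim that
$$u_i[\gamma]_s=\begin{cases}[\gamma|]_{s+e_i}&s_i\ne-1,\\ [\iota_*\gamma]_{s+e_i}+\mu\,y_i[\gamma]_{s+2e_i}&s_i=-1.\end{cases}\tag{4.2}$$
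Here $\gamma|$ is the restriction, $\iota_*$ is the Gysin map, and $\mu$ is a constant whose value we do not need.

The terms without $y$ are the Chen–Ruan product. Consider a term with $k>0$ extra insertions, of which $k_j$ equal $[1]_{e_j}$. Let $s'$ be its output sector, so the last marking has contact order $-s'$.

Up to a finite cover, the moduli space of constant maps is $\overline M_{0,k+3}$ times a stratum. By orbifold Riemann–Roch, each divisor $D_j$ involved contributes rank $\nu_j-1$ to the obstruction bundle. This rank is $1$ if $s_j<0<s'_j$, and is $0$ otherwise. In the first case $k_j+\delta_{ij}=s_j'-s_j\ge2$.

So the total rank $\rho$ satisfies $2\rho\le k+1$. All insertions come from the stratum, so a nonzero integral needs $\rho\ge k$. Hence $k=\rho=1$, $j=i$ and $s_i=-1$. Integration over $\overline M_{0,4}$ then gives a constant. This proves (4.2).

Define a linear map $\Psi_1:M_1\to\mathcal E_1$ by
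$$\Psi_1([1]_p)=u^p\delta\ \ (p\in B),\qquad \Psi_1(H^{>0})=0,\qquad \Psi_1(y_ix)=-\partial_i\Psi_1(x),$$
where $H^{>0}$ is the part of positive degree. Clearly $\Psi_1\circ(\alpha_a\cup)=0$.

The map $\Psi_1$ also commutes with $u_i$. It suffices to check this on $H$. By (4.2), the only thing to verify is that $\partial_i(u^p\delta)=0$ when $p_i=1$. The operator $\partial_iu_i$ acts on $\mathcal E_1$ as multiplication by the $i$-th weight, as one sees on the Čech complex. Since $u^{p-e_i}\delta$ has $i$-th weight zero, the claim follows.

**Step 3: flat extension.** Put $\nabla=\sum_a\nabla_a$. On $\mathfrak m^jM/\mathfrak m^{j+1}M$ it acts as $j$ plus a nilpotent operator. Hence its generalized kernel $M^0$ maps isomorphically to $M_1$, and $M=S_m\otimes M^0$. The operators $u_i,y_i,\nabla_a$ commute with $\nabla$, so they preserve $M^0$.

Using Lemma 1(a), define
$$\Psi=\mathrm{id}\otimes\Psi_1:\ M=S_m\otimes M^0\longrightarrow S_m\otimes\mathcal E_1=\mathcal E_m .$$
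This map is $A_m$-linear and preserves weights. It satisfies $\Psi y_i=-\partial_i\Psi$ and $\Psi\nabla_a=\theta_a\Psi$. By (4.1),
$$\Psi(F_k)\subset\mathcal E_m^{(k+1)}.\tag{4.3}$$
In particular $\Psi(1)$ lies in $\omega_{R_m/S_m}$. It lifts $\delta$, so it is a generator.

**Step 4: very negative sectors are killed.** The image $\Psi(H)$ is killed by $\mathfrak a^{n+2}$. So it lies in $S_m\otimes\mathcal E_1^{(n+2+m)}$. This is a finitely generated $\mathbb C[u]$-module, so its weights are bounded below in every coordinate.

Thus there is an $l\ge1$ such that $\Psi(H_s)=0$ whenever some $s_i\le-l$. Let $\mathcal N\subset F_{n+1}$ be the $A_m$-submodule generated by these sectors. Then $\Psi(\mathcal N)=0$.

**Step 5: restriction to the smooth fibre.** Choose a graded lift $V\to H_0$, $\gamma\mapsto\tilde\gamma$, by classes pulled back along $\pi$. Then
$$H_0=\tilde V+\sum_i\iota_*H^{\rm even}(D_i).\tag{4.4}$$
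For the semistable model, this follows from the Clemens–Schmid sequence [Cl] and strictness of weights. For a modification, note that $x-\pi^*\pi_*x$ vanishes off the central fibre. Any class vanishing there is a sum of Gysin images [De, 8.2.8].

We claim that the level zero part of $F_{n+1}$ is contained in
$$\tilde V\otimes S_m+\mathcal N+\sum_i y_iF_n .\tag{4.5}$$
By Nakayama's lemma, we may check this modulo $\mathfrak m$. A sector $s\ne0$ of level zero has some $s_i<0$, and then $[\gamma]_s=u_i^l[\gamma]_{s-le_i}$ by (4.2). For $\gamma\in H^{\rm even}(D_i)$, the same formula gives
$$[\iota_*\gamma]_0=u_i^l[\gamma]_{-le_i}-\mu\,y_i[\gamma]_{e_i}.$$
Together with (4.4), this proves the claim.

Let $\operatorname{res}:M\to V\otimes S_m[y]$ restrict $H_0$ to $X$ and kill all other sectors. Curves meeting $X$ lie in $X$ and have no twisted markings. So $\operatorname{res}$ takes $*$ to $\star$. It therefore takes $u_i$ to $\partial/\partial y_i$, and it kills $\mathcal N$.

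Fix $\gamma\in V$ and $a\le h$. By (4.5) we can write
$$\nabla_a\tilde\gamma-\widetilde{\alpha_a\star\gamma}=\tilde v+x+\sum_i y_ix_i ,$$
with $v\in V\otimes S_m$, $x\in\mathcal N$, and $x_i\in F_n$ of level $b_i$. Applying $\operatorname{res}$ and setting $y=0$ gives $v=0$.

Now put $\phi(\gamma)=\Psi(\tilde\gamma)$ and $\eta_{ai}(\gamma)=-\Psi(x_i)$, for $\gamma$ in a basis of $V$. These lie in $\mathcal E_m^{(n+1)}$ by (4.3). Applying $\Psi$ to the last display gives (R1). Step 3 gives (R2).

For (R3), work modulo $(t_1,\dots,t_h)$. Only curves contracted by $\pi$ then contribute. On such curves all evaluation maps agree after composing with $\pi$. So the operator $\tilde\gamma\cup$ commutes with $\nabla$ and preserves its generalized kernel. If $\deg\gamma>0$, then $\Psi_1\circ(\tilde\gamma\cup)=0$, and hence $\Psi\circ(\tilde\gamma\cup)=0$. Evaluating at $1$ gives (R3). ∎

## 5. The Gross–Siebert mirror

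**Proposition 4.** *The Gross–Siebert algebra $R=S[u_i:i\in I]/\mathfrak a$ has a realization with $\phi(1)=\Omega$.*

*Proof.* Fix $m$. Choose $\pi$ so that (2.1) holds whenever $\deg\beta<m$ and $r$ has level at most $n+2$. Let $D'_j$, for $j\in I'\setminus I$, be the exceptional divisors.

**Change of base.** Let $\mathbb k$ be an algebraic closure of $\operatorname{Frac}\mathbb C[[t'_{h+1},\dots,t'_{h'}]]$. Put $\Lambda=\mathbb k[[t'_1,\dots,t'_h]]$.

The $\pi^*\alpha_a$ and the exceptional divisors form a basis of $N^1(\mathcal X'/C)_{\mathbb Q}$. So there are $t_a\in\mathbb k^*t'_a$ and $\epsilon_j\in\mathbb k^*$ with
$$t'^{\beta'}=t^{\pi_*\beta'}\prod_j\epsilon_j^{D'_j\cdot\beta'}.$$
Thus $\Lambda=\mathbb k[[t_1,\dots,t_h]]$ contains both $S$ and $S'$, compatibly with $\theta_1,\dots,\theta_h$. The two quantum products on $V\otimes\Lambda$ agree, since curves in $X$ miss the $D'_j$.

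By Proposition 3 and base change, $R'_\Lambda$ has a realization. Put $\hat\vartheta_p=\prod_j\epsilon_j^{-p_j}[1]_p$, where $p_j$ is the contact order of $p$ with $D'_j$. In this basis, the coefficient of $t^\beta$ in the structure constants is the right side of (2.1).

**The special fibre.** Modulo $(t_1,\dots,t_h)$, the product $\hat\vartheta_p\hat\vartheta_q$ is a multiple of $\hat\vartheta_{p+q}$. It is zero if $p+q\notin B$.

Suppose $p$ and $q$ lie in one cone of the subdivision. Then a contributing class is contracted by $\pi$ and has degree zero on every $D'_j$. So it is zero, and the multiple is $1$. In particular, no $\hat\vartheta_p$ is nilpotent.

For $\sigma\in\Delta$, (2.1) shows that $u_\sigma=\hat\vartheta_{\sum_{i\in\sigma}e_i}$ in the special fibre. So $u_\sigma$ is not nilpotent. Hence for every $p\in B$, the monomial $u^p$ is a nonzero multiple of $\hat\vartheta_p$.

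It follows that $R'_\Lambda=\Lambda[u_i:i\in I]/\mathfrak b$ is a flat deformation of $\mathbb k[\Delta]$. Taking residues in the exceptional variables (§3) gives a realization for this presentation.

**Comparison.** Minimal nonfaces of $\Delta$ have at most $n+2$ elements. By flatness, $\mathfrak a$ and $\mathfrak b$ are generated in levels at most $n+2$. So (2.1) shows that they agree modulo $\mathfrak m^m$. Thus $R_m\otimes\mathbb k$ has a realization. Since $m$ was arbitrary, Lemma 2 gives a realization of $R$.

**Normalization.** Fix a maximal face $\sigma$. Localizing $\mathcal E_m$ at $u_\sigma$ and taking the coefficient of $du/\prod_{i\in I}u_i$ defines, in the limit, an $S$-linear map $\Pi:\mathcal E\to S$. It kills each $\partial_i\mathcal E$ and commutes with each $\theta_a$.

We have $\Pi(\Omega)=\pm1$. Indeed $z_i/u_i-1$ is nilpotent on a chart, so $\bigwedge dz_i/z_i-\bigwedge du_i/u_i$ is exact.

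By (R1), $\theta_a\Pi\phi(\gamma)=\Pi\phi(\alpha_a\star\gamma)$. By (R3), $\Pi\phi(V^{>0})\subset\mathfrak m$. Descending induction on degree shows that $\Pi\phi(V^{>0})=0$, and then that $\Pi\phi(1)$ is constant. Since $\phi(1)\in S^*\Omega$, it is a nonzero constant multiple of $\Omega$. Rescale. ∎

## 6. The singularities of the mirror

### 6.1. Minimal rational curves

In this subsection we specialize all $t_a$ to one variable $t$. Fix a face $\tau$ that is neither empty nor maximal. The boundary $\partial$ of $D_\tau$ is a nonzero anticanonical divisor, so $D_\tau$ is uniruled.

Let $z\in D_\tau$ be very general. Let $d=d_\tau$ be the least degree of a rational curve in $D_\tau$ through $z$. Choose $d'$ larger than $|D_i\cdot\beta|$ for all $i$ and all effective $\beta$ with $\deg\beta\le d$.

Call $p\in B$ *deep* if $p_i\ge d'$ for all $i\in\tau$. A deep $p$ is *inner* if its support is $\tau$, and *outer* otherwise. Let $O\subset R/t^{d+1}$ be the $\mathbb C[t]$-span of the outer $\vartheta_p$.

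**Lemma 5.** *In $R/t^{d+1}$:*

(a) *If $p$ is outer and $q$ is inner, then $\vartheta_p\vartheta_q\in O$.*

(b) *There are outer $p,q$ with $\vartheta_p\vartheta_q\in O+t^d\sum_{r\ \rm inner}N_r\vartheta_r$, where the $N_r\in\mathbb Q$ are not all zero.*

*Proof.* Let $f:\mathbb P^1\to D_\tau$ be a nonconstant map through $z$, and suppose $k=\#f^{-1}(\partial)\le2$. Apply generic smoothness to the spaces of maps with prescribed contact orders at $0$ and $\infty$, as in [KY]. It shows that $f^*T_{D_\tau}(-\log\partial)$ is generically generated by global sections. This bundle has degree zero, so it is trivial. It receives a nonzero map from $\mathcal O(2-k)$, so $k=2$.

Thus every rational curve through $z$ has at least two boundary points. If it has exactly two, the pullback of the log tangent bundle is trivial.

**The contributing maps.** If $p,q$ are deep, so is every $r$ occurring in $\vartheta_p\vartheta_q$. Let $p$ be outer, $q$ deep, $r$ inner, and $\deg\beta\le d$. Consider a punctured map for $N^\beta_{pqr}$ with $x_{\rm out}\mapsto z$.

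Follow the chain of components from $x_{\rm out}$ to $x_1$. For $i\in\tau$, balancing shows that the tropical $D_i$-coordinate has slope at least $p_i-|D_i\cdot\beta'|>0$ along each edge. Here $\beta'$ is the class of the part beyond that edge. The first component lies in $D_\tau$, since its contact orders at $x_{\rm out}$ are negative. Hence the whole chain lies in $D_\tau$.

Since $x_1$ maps to $\partial$, the chain contains a noncontracted component $C_1$ through $z$. So $\deg\beta=d$, and every other component is contracted.

The component $C_1$ meets $\partial$ only at special points. If the domain were reducible, stability would leave at most two special points on $C_1$, and one of them would map to $z$. This is impossible. So the domain is $C_1$, and both $x_1$ and $x_2$ have nonzero contact with $\partial$. In particular $q$ is outer. This proves (a).

For these maps, $f^*T_{\mathcal X}(-\log D)$ is an extension of trivial bundles, so it is trivial. The relative obstruction theory of [GS1, §3] is given by the cohomology of $f^*T_{\mathcal X}(-\log D)(-x_{\rm out})$, which vanishes. So the virtual class is the fundamental class. Therefore $N^\beta_{pqr}\ge0$, with strict inequality if the moduli space is nonempty.

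**Existence.** Consider one-pointed genus zero stable maps to $D_\tau$ of degree $d$, with the marking sent to $z$. By minimality, all are irreducible and birational onto their images. They are free because $z$ is very general. A component $\mathcal H$ of their moduli space is thus projective of dimension $e-2$, where $e=\deg f^*\partial$.

Put the marking at $\infty$. Then $f^*\partial$ is a divisor of degree $e$ on $\mathbb A^1$, not supported at one point. Its class modulo affine transformations defines a morphism
$$\mathcal H\to\mathbb P(2,3,\dots,e).$$
This morphism is finite. Otherwise some fibre contains a complete curve. Over a cover of that curve, the universal $\mathbb P^1$-bundle has three disjoint sections, so it is trivial. One section is contracted to $z$, so the rigidity lemma makes the family of maps constant, a contradiction.

The morphism is therefore surjective, by dimension. So some $f\in\mathcal H$, of class $\beta$ say, has exactly two boundary points.

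Choose outer $p,q$ extending its two contact orders with $\partial$. Then $r=p+q-D\cdot\beta$ is inner. For $i\in\tau$, the bundle $f^*\mathcal O(D_i)$ has degree $p_i+q_i-r_i$. So it is isomorphic to $\mathcal O(p_ix_1+q_ix_2-r_ix_{\rm out})$.

These isomorphisms lift $f$ to a punctured map with basic monoid $\mathbb N^\tau$. The evaluation map is strict at this point, so the logarithmic point constraint is just $f(x_{\rm out})=z$. Hence $N^\beta_{pqr}>0$, proving (b). ∎

### 6.2. Proof of Theorem A(1)

By §2.1 and flatness, $\check X_K$ is Gorenstein, geometrically reduced and geometrically connected, with trivial dualizing sheaf. Gorenstein rational singularities are normal and canonical. So it suffices to prove that the singularities are rational. Suppose they are not, and fix $m$ larger than every $d_\tau$.

**Step 1: reduction to positive characteristic.** The algebra $R$ descends to a flat graded algebra over a finitely generated subalgebra $S^\circ\subset S$. Having rational singularities is open in flat projective families [El]. So no fibre of the projective family over $S^\circ$ has rational singularities.

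Apply Artin approximation to the map $S^\circ\to\mathbb C[[t]]$ given by $t_a\mapsto t$. We obtain a family over a smooth affine curve with étale coordinate $t$, agreeing with ours modulo $t^m$. Call its graded algebra $\bar R$.

After shrinking the curve, $Z=\operatorname{Spec}\bar R$ is reduced and Gorenstein, and $\omega_Z$ has a generator $\bar\Omega\wedge dt$ with $\bar\Omega\equiv\Omega \pmod{t^m}$. For a resolution $\rho:\tilde Z\to Z$, write $\rho_*\omega_{\tilde Z}=J\omega_Z$. The ideal $J$ is homogeneous. By Kempf's criterion, its zero locus has positive dimensional generic fibre over the curve.

Spread out these data and reduce to a general finite field $k$ of large characteristic $\ell>m$. Then §2.2 and Lemma 5 still hold, and a nonzero $N_r$ remains nonzero for each $\tau$. Put
$$P=J[t^{-1}]\cap\bar R,$$
and let $P_0$ be its image in $k[\Delta]$. The quotient $\bar R/P$ has no $t$-torsion and is graded. So $k[\Delta]/P_0$ has positive dimension.

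**Step 2: the Cartier operator.** The Cartier operator $\mathsf C$ on rational top forms preserves both $\omega_Z$ and $\rho_*\omega_{\tilde Z}$; compare [Sm]. Let $f\in P$ and $0\le j<m$. Then
$$\mathsf C\Big(t^{-j}f\,\bar\Omega\wedge\frac{dt}t\Big)=t^{-1}\,\mathsf C\big(t^{\ell-j-1}f\,\bar\Omega\wedge dt\big)=f_j\,\bar\Omega\wedge\frac{dt}t$$
for some $f_j\in P$.

On a torus chart $x$, we have $\bar\Omega\equiv\pm\bigwedge dz_i/z_i\pmod{t^m}$. The Cartier operator on the torus therefore gives
$$f_j|_{t=0}=\sum_v\big([t^jz^{\ell v}]\,\varepsilon_x(f)\big)^{1/\ell}z^v.\tag{6.1}$$

For $j=0$, this says that $P_0$ is stable under the map $\varphi(au^p)=a^{1/\ell}u^{p/\ell}$, which is zero unless $\ell\mid p$. Suppose $f\in P_0$ contains a monomial $u^p$ with support $\tau$. For large $e$, the element $\varphi^e(u_\tau^{\ell^e}u^{-p}f)$ is a nonzero multiple of $u_\tau$. Hence $P_0$ is a squarefree monomial ideal.

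Choose $\tau$ maximal among the faces with $u_\tau\notin P_0$. It is nonempty by Step 1. It is not a maximal face of $\Delta$, because $Z$ is smooth along the open tori of its special fibre.

No element of $P_0$ contains a monomial with support $\tau$. So (6.1) and §2.2 give
$$[\vartheta_{\ell r}]f\equiv0\pmod{t^m}\qquad\text{for } f\in P,\ \operatorname{supp}r=\tau.\tag{6.2}$$

**Step 3: contradiction.** Work modulo $t^{d+1}$, where $d=d_\tau$. The ring $(\bar R/P)[u_\tau^{-1}]$ is flat over $k[t]/t^{d+1}$. By maximality of $\tau$, its special fibre is a torus with coordinates $u_i$, $i\in\tau$. So we have a map
$$\chi:\bar R\to(\bar R/P)[u_\tau^{-1}]=(k[t]/t^{d+1})[u_i^{\pm1}:i\in\tau].$$

We claim that $\chi(\vartheta_p)=0$ for every outer $p$. Otherwise $t^e\chi(\vartheta_p)=t^dG$ for some $e\ge0$ and some nonzero Laurent polynomial $G$ over $k$. For large $L$ we then have $u_\tau^L(t^e\vartheta_p-t^dG)\in P$.

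By homogeneity of the structure constants, each $\vartheta_q$ is a combination of monomials $t^{\deg\beta}u^{q-D\cdot\beta}$ with $\deg\beta\le d$. So if $q$ is inner with large coordinates, then $\vartheta_q=u_\tau^Lw$ with $w\equiv u^q/u_\tau^L\pmod t$. Multiplying by $w$ gives
$$t^e\vartheta_p\vartheta_q-t^dG\,u^q\in P .$$
Choose $q$ so that $Gu^q$ contains a monomial $u^{\ell r}$. By Lemma 5(a), the first term has zero $\vartheta_{\ell r}$-coefficient. The second term does not. This contradicts (6.2), and proves the claim.

Now apply $\chi$ to Lemma 5(b). We get $t^d\sum_rN_ru^r=0$, which is false. ∎

## 7. Hodge theory

### Proof of Theorem A(2)

By A(1), $R$ is a domain. Let $\mathbb L$ be its fraction field. Choose some of the $u_i$ forming a transcendence basis of $\mathbb L/K$. The completion of $A$ at the prime $\mathfrak a$ is then a power series ring over $\mathbb L$ in the remaining variables, centred at their images in $\mathbb L$.

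Taking residues in these variables, as in §3, gives a map $\mathcal E\to\Omega^{n+1}_{\mathbb L/K}$. It sends each $\partial_i\mathcal E$ to exact forms. On cohomology, it takes $\theta_a$ to the Gauss–Manin operator.

We have $\mathbb L=K(Y)(u_1)$. Take one more residue, at $u_1=0$. Proposition 4 now gives a flat map
$$V\otimes K\to H^n_{\rm dR}(K(Y)/K),\qquad 1\mapsto\Omega .$$

So if $\mathcal P(\nabla)1=0$, the class $\mathcal P\Omega\in H^n_{\rm dR}(Y/K)$ vanishes on a dense open subset of $Y$. It is primitive, because $\Omega$ is.

Let $G$ be the space of primitive classes vanishing on that open subset. It is flat. After embedding $K$ in $\mathbb C$, it is a Hodge substructure with no $(n,0)$ or $(0,n)$ part [De, 8.2.8]. Hence $Q$ is nondegenerate on $G$, and $\Omega\in G^\perp$. Since $G^\perp$ is flat, $\mathcal P\Omega\in G\cap G^\perp=0$. ∎

### A normal form along lines

The statements of Theorem A do not depend on the resolution. Enlarge $S^\circ$ so that $\Omega$ is defined over it. Take $Y$ from a simultaneous resolution over a smooth dense open set $U\subset\operatorname{Spec}S^\circ$, chosen to be an isomorphism over the smooth loci. Resolve $\operatorname{Spec}S^\circ$ so that the complement of $U$ has normal crossings.

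For $\lambda$ in a dense Zariski open subset of $\mathbb C^h$, the arc $t=\lambda s$ maps generically to $U$. So it lifts to this resolution. Along it, $\theta=\sum_a\theta_a$ becomes $s\partial_s$.

Take local coordinates $(w,v)$ at the centre of the lifted arc, with boundary $\prod w_j=0$. After extracting roots of the $w_j$ and allowing a root of $s$, the local monodromies are unipotent. We can write the arc as $w_j=s^{m_j}e^{\epsilon_j(s)}$, $v=v(s)$, with $\epsilon(0)=v(0)=0$.

By regularity and the nilpotent orbit theorem [Sc], there is a frame in which the connection is $d+\sum N_j\,d\log w_j$ and the Hodge filtration $F^\bullet(w,v)$ is holomorphic. Thus along the arc, $H^n_{\rm dR}$ becomes a trivial bundle with connection $\theta+N$, where $N=\sum m_jN_j$. Its Hodge filtration is
$$e^{\sum\epsilon_jN_j}F^\bullet\big((s^{m_j}e^{\epsilon_j})_j,\,v\big).\tag{7.1}$$

**Lemma 6.** $Q(\Omega,\theta^n\Omega)\ne0$.

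*Proof.* By A(1), $F^n(0,0)$ is spanned by one vector $x$. By (7.1) and Griffiths transversality, it suffices to show that $Q(x,N^nx)\ne0$.

The pair $(N,F^\bullet(0,0))$ is the limit mixed Hodge structure of the convergent arc $\epsilon=v=0$. Over this arc, the central fibre of the unresolved family is $\operatorname{Proj}\mathbb C[\Delta]$. It contains a torus $(\mathbb C^*)^n$ as an open subset of its smooth locus. Extend the resolved family over the disc without changing this torus.

Restriction of nearby cycles gives a morphism of mixed Hodge structures [Sa]
$$H^n_{\lim}\to H^n((\mathbb C^*)^n)=\mathbb Q(-n).$$
It is nonzero. Indeed, the compact torus deforms to a cycle in nearby fibres, on which $\Omega$ has integral close to $\pm(2\pi i)^n$.

So the graded piece of weight $2n$ is nonzero. It has type $(n,n)$, so it is spanned by the image of $x$. Then $N^nx$ spans the piece of weight $0$, which is dual to it under $Q$. ∎

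### Proof of Theorem A(3)

By Nakayama's lemma and induction, $W^{\le k}\otimes K$ is spanned by the $\nabla$-derivatives of $1$ of order at most $k$. So A(2) gives a flat map $\Phi$ with $\Phi(1)=\Omega$. By Griffiths transversality, $\Phi(W^{\le k})\subset F^{n-k}$.

Let $\mathrm{pt}\in W^n$ be the point class, and put $c=Q(\Omega,\Phi(\mathrm{pt}))\in K$. Then
$$Q(\Omega,\Phi y)=c\,(1,y)\quad\text{for all }y.\tag{7.2}$$
By Lemma 6, $c\ne0$.

We show that $c$ is constant. The class $\mathrm{pt}$ is flat, so $\psi(x)=Q(\Phi x,\Phi(\mathrm{pt}))$ is a flat functional. Suppose $\psi$ vanishes on $W^{>k}$, where $k\ge1$. Then $\psi$ takes constant values on $W^k$.

For $\gamma\in W^{k-1}$, the series $\theta_a\psi(\gamma)=\psi(\alpha_a\star\gamma)$ has constant term $\psi(\alpha_a\cup\gamma)$. An element of $S\cap\theta_aK$ has no constant term, as one sees by expanding in $t_a$. So $\psi$ vanishes on $W^k$. By descending induction $\psi(W^{>0})=0$, and therefore $c=\psi(1)$ is constant.

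The flat pairings $Q(\Phi x,\Phi y)$ and $c\,(x,y)$ agree for $x=1$, by (7.2). Since $1$ generates $W\otimes K$, they agree everywhere. So $\Phi$ is injective.

Finally, suppose $\Phi x\in F^{n-k}$. Then $\Phi x$ is orthogonal to $F^{k+1}\supset\Phi(W^{\le n-k-1})$. Hence $x\in W^{\le k}\otimes K$. ∎

## 8. Proof of Corollary B

The formula is (7.2) with $y=\nabla_a\nabla_b\nabla_e1$. It remains to prove convergence. (McLean [Mc] has recently obtained general bounds on genus zero invariants by other methods.)

Let $L$ be the fundamental solution, defined by $L\nabla_a=(\theta_a+\alpha_a\cup)L$ and $L|_{t=0}=\mathrm{id}$. It is an isometry, and
$$L-\mathrm{id}\ \text{raises degree},\qquad L(1)\in1+W^{\ge2}.\tag{8.1}$$
The $W^2$-component of $L(1)$ is $\sum_\beta\mathrm{GW}_\beta\,t^\beta\,\mathrm{PD}(\beta)$. So it suffices to show that $L(1)$ converges.

Restrict to a general line $t=\lambda s$, and use the normal form of §7. The map $\iota=\Phi L^{-1}$ is flat between two connections with constant nilpotent matrices. So it is constant. The formal series $(\epsilon,v,L)$ therefore satisfy (8.1) together with
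$$\iota L(1)\in F^3,\qquad \iota L(W^{\le1})\subset F^2,$$
where $F^\bullet$ is the filtration (7.1). These are analytic equations in $\epsilon$, $v$, $L$ and a root of $s$.

Płoski's theorem [Pł] says that a formal solution of analytic equations comes from a convergent solution with extra parameters $\zeta$, by substituting formal series for $\zeta$.

In this convergent family, Griffiths transversality gives $\iota\,\partial_\zeta L(1)\in F^2$. Since $Q(F^2,F^2)=0$, the vector $\partial_\zeta L(1)$ is orthogonal to $L(W^{\le1})$. It lies in $W^{\ge2}$, so it is also orthogonal to $W^{\ge2}$. These two spaces span $W$, so $\partial_\zeta L(1)=0$. Hence the original series $L(1)$ converges on the line.

Write $L(1)=\sum_kJ_k(t)$, with $J_k$ homogeneous of degree $k$. By Baire's theorem, there are a constant $C_0$ and a ball of directions $\lambda$ on which $|J_k(\lambda)|\le C_0^k$ for all $k\ge1$. Cauchy's estimates then give an exponential bound on the unit ball. So $L(1)$ converges near $0$. ∎

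## References

- [BH] S. Bai, S. Haney, *On intrinsic homological mirror symmetry for toric degenerations*, arXiv:2609.21720.
- [BNR] L. Battistella, N. Nabijou, D. Ranganathan, *Logarithmic negative tangency and root stacks*, arXiv:2402.08014.
- [CdGP] P. Candelas, X. de la Ossa, P. Green, L. Parkes, *A pair of Calabi–Yau manifolds as an exactly soluble superconformal theory*, Nuclear Phys. B 359 (1991).
- [Cl] C. H. Clemens, *Degeneration of Kähler manifolds*, Duke Math. J. 44 (1977).
- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).
- [GHS] M. Gross, P. Hacking, B. Siebert, *Theta functions on varieties with effective anti-canonical class*, Mem. Amer. Math. Soc. 278 (2022).
- [Gi] A. Givental, *A mirror theorem for toric complete intersections*, Progr. Math. 160 (1998).
- [GPS] S. Ganatra, T. Perutz, N. Sheridan, *Mirror symmetry: from categories to curve counts*, arXiv:1510.03839.
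- [GS1] M. Gross, B. Siebert, *Intrinsic mirror symmetry*, arXiv:1909.07649.
- [GS2] M. Gross, B. Siebert, *The canonical wall structure and intrinsic mirror symmetry*, Invent. Math. 229 (2022).
- [J1] S. Johnston, *Intrinsic mirror symmetry and Frobenius structure theorem via Gromov–Witten theory of root stacks*, arXiv, March 2024.
- [J2] S. Johnston, *Quantum periods, toric degenerations and intrinsic mirror symmetry*, arXiv:2501.01408.
- [KW] S. Keel, L. White, *Log Calabi–Yau mirror symmetry and non-archimedean disks*, arXiv:2411.04067.
- [KX] J. Kollár, C. Xu, *The dual complex of Calabi–Yau pairs*, Invent. Math. 205 (2016).
- [KY] S. Keel, T. Y. Yu, *The Frobenius structure theorem for affine log Calabi–Yau varieties containing a torus*, Ann. of Math. 198 (2023).
- [LLY] B. Lian, K. Liu, S.-T. Yau, *Mirror principle I, II*, Asian J. Math. 1 (1997), 3 (1999).
- [Mc] M. McLean, *Bounds for genus zero Gromov–Witten invariants*, arXiv:2606.16997.
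- [NX] J. Nicaise, C. Xu, *The essential skeleton of a degeneration of algebraic varieties*, Amer. J. Math. 138 (2016).
- [Pł] A. Płoski, *Formal and convergent solutions of analytic equations*, arXiv:1505.04709.
- [PS] D. Pomerleano, P. Seidel, *The quantum connection, Fourier–Laplace transform, and families of $A_\infty$-categories*, arXiv:2308.13567.
- [RS] H. Ruddat, B. Siebert, *Period integrals from wall structures via tropical cycles, canonical coordinates in mirror symmetry and analyticity of toric degenerations*, Publ. Math. IHÉS 132 (2020).
- [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).
- [Sm] K. Smith, *F-rational rings have rational singularities*, Amer. J. Math. 119 (1997).
- [St] R. Stanley, *Combinatorics and Commutative Algebra*, 2nd ed., Birkhäuser, 1996.
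- [TY] H.-H. Tseng, F. You, *A Gromov–Witten theory for simple normal-crossing pairs without log geometry*, arXiv:2008.04844.
- [vGRS] M. van Garrel, H. Ruddat, B. Siebert, *Intrinsic enumerative mirror symmetry: Takahashi's log mirror symmetry for $(\mathbb P^2,E)$ revisited*, arXiv:2505.22380.
- [vGS] M. van Garrel, B. Siebert, *From wall structures to closed mirror symmetry. The case of $K_{\mathbb P^2}$*, arXiv:2610.04252.
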